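\documentclass[11pt]{article}
\usepackage[margin=28mm]{geometry}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{corollary}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newcommand{\rd}{\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\JS}{\mathrm{JS}}
\allowdisplaybreaks

\title{Admissible estimators dominating the James--Stein positive-part estimator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper studies the long-standing problem of finding an admissible estimator of a $p$-variate normal mean which dominates the James--Stein positive-part estimator under quadratic loss. For every $p\ge3$ we obtain such an estimator by adding finitely many uniform distributions on spheres to a fixed scale mixture of normal priors. Their radii and weights are determined by a convex minimization problem. For $p=3$ we give a fully explicit solution, whose prior consists of a point mass, two spheres and a truncated harmonic density. For spherically symmetric distributions with unknown scale, we give an explicit recursion of proper Bayes estimators which converges to an admissible estimator at least as good as the positive-part estimator.
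\end{abstract}

\section{Introduction}
Let
\[
X\sim N_p(\theta,I),\qquad p\ge3,
\]
and let estimators of $\theta$ be compared by the risk $R(\theta,\delta)=E\|\delta(X)-\theta\|^2$. The estimator $\delta_\JS=\{1-(p-2)/\|X\|^2\}X$ of James and Stein (1961) dominates $X$. It is dominated in turn by
\begin{equation}\label{plus}
\delta_+=\Bigl(1-\frac{p-2}{\|X\|^2}\Bigr)_+X
\end{equation}
(Baranchik, 1964). By Brown (1971), admissible estimators are generalized Bayes and hence analytic, so $\delta_+$ is also inadmissible. Our aim is to identify an \emph{admissible} estimator which dominates $\delta_+$.

Section \ref{sec:risk} gives an expression for the risk difference and a preliminary strict improvement on $\delta_+$. Section \ref{sec:general} treats all $p\ge3$. We show that there is an admissible estimator $X+\nabla\log m(X)$ dominating $\delta_+$, where
\begin{equation}\label{closed}
m(x)=\int_0^1t^{p/2-2}\log\frac et\;e^{-t\|x\|^2/2}\,\rd t
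+e^{-\|x\|^2/2}\sum_{i=1}^{K}w_i\;{}_0F_1\Bigl(;\frac p2;\frac{\rho_i^2\|x\|^2}{4}\Bigr).
\end{equation}
Here $K$ is finite, and the constants $w_i>0$ and $\rho_i\ge0$ come from the unique minimizer of an explicit convex functional.

Section \ref{sec:three} gives a solution for $p=3$ in which every constant is specified. Let $\varphi$ and $\Phi$ be the standard normal density and distribution function, and let
\begin{equation}\label{v}
\begin{split}
v(r)&=3.08\,r\varphi(r)+1.586\{\varphi(r-2.5)-\varphi(r+2.5)\}\\
&\quad+0.871\{\varphi(r-3.75)-\varphi(r+3.75)\}+\Phi(r-4.12)-\Phi(-r-4.12).
\end{split}
\end{equation}
Then
\begin{equation}\label{explicit}
\Bigl(1-\frac1{\|X\|^2}+\frac{v'(\|X\|)}{\|X\|\,v(\|X\|)}\Bigr)X
\end{equation}
is admissible, and its risk is strictly smaller than that of $\delta_+$ at every $\theta$.

Section \ref{sec:scale} considers the spherically symmetric model with unknown scale of Maruyama and Strawderman (2020). There we construct an admissible improvement as the limit of an explicit sequence of proper Bayes estimators. Section \ref{sec:cr} contains concluding remarks, and the proofs are in the Appendices.

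The corresponding problem for $\delta_\JS$ was solved by Kubokawa (1991), who showed that the admissible generalized Bayes estimator under the harmonic prior $\|\theta\|^{2-p}$ dominates $\delta_\JS$. With unknown scale, Maruyama and Strawderman (2020) proved that its analogue is admissible among equivariant estimators. Maruyama and Strawderman (2023) proved admissibility among all estimators in the Gaussian case. Kubokawa's estimator has the same risk as $\delta_\JS$ at the origin, however, so it does not dominate $\delta_+$.

The positive-part estimator is harder to improve. Bock (1988) and Brown (1988) showed that no estimator has a uniformly smaller unbiased estimator of risk; see also Rukhin (1995). Shao and Strawderman (1994) found the first explicit improvements on $\delta_+$, but these are not analytic and so are inadmissible. Maruyama (2007) and Maruyama and Takemura (2026) gave smooth families which approach $\delta_+$, and proved that they dominate $\delta_\JS$. The existence of some admissible improvement on $\delta_+$ follows from the complete class theorem. To our knowledge, none has previously been exhibited in any dimension.

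\section{The risk difference}\label{sec:risk}
Let $\varphi_p$ be the density of $N_p(0,I)$. For a measure $\Pi$, put $m_\Pi=\varphi_p*\Pi$. The generalized Bayes estimator is $\delta_\Pi=X+\nabla\log m_\Pi(X)$. We use the following published result.

\begin{thm}[Brown, 1971]\label{thm:brown}
Suppose that $\Pi$ is spherically symmetric, that $\nabla\log m_\Pi$ is bounded, and that $\int_1^\infty r^{1-p}m_\Pi(r)^{-1}\rd r=\infty$, where $r=\|x\|$. Then $\delta_\Pi$ is admissible among all estimators.
\end{thm}

Write
\[
G(\theta,\delta)=R(\theta,\delta_+)-R(\theta,\delta),\qquad k=p/2-1,\qquad W=\|X\|^2 .
\]
For a bounded Lipschitz function $g$, the identity of Stein (1981) shows that the estimator
\begin{equation}\label{gform}
\delta=\Bigl(1-\frac{2k-g(W)}{W}\Bigr)X
\end{equation}
satisfies
\begin{equation}\label{sure}
R(\theta,\delta_\JS)-R(\theta,\delta)=E[\mathcal Sg(W)],\qquad \mathcal Sg(w)=-\frac{g^2(w)}w-4g'(w).
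\end{equation}
The estimator $\delta_+$ corresponds to $g_+(w)=(2k-w)_+$. Let $g=g_++\xi$ and $\omega_j(w)=w^{k+j-1}e^{-w/2}$. The Poisson mixture representation of $W$ and an integration by parts give
\begin{equation}\label{poisson}
\begin{split}
G(\theta,\delta)&=\sum_{j\ge0}\frac{e^{-\|\theta\|^2/2}(\|\theta\|^2/2)^j}{j!\,2^{p/2+j}\Gamma(p/2+j)}\,\Gamma_j(\xi),\\
\Gamma_j(\xi)&=\int_0^\infty\xi\,\{4j-2(w-2k)_+-\xi\}\,\omega_j\,\rd w .
\end{split}
\end{equation}

\begin{remark}
If $\xi\not\equiv0$ and $\Gamma_0(\xi)\ge0$, then $\xi(w)<0$ for some $w>2k$. So an improvement on $\delta_+$ of the form \eqref{gform} must shrink more than $\delta_\JS$ somewhere. This excludes the class of Kubokawa (1994). It also excludes every spherically symmetric prior with a superharmonic marginal, since then $r^{p-2}m_\Pi(r)$ is nondecreasing and $g\ge0$.
\end{remark}

Let $\Pi_0$ be the mixture of $N_p(0,(1/t-1)I)$ with mixing density $(2\pi)^{p/2}t^{-2}\log(e/t)$ on $(0,1)$. Its marginal $m_0$ is the first term of \eqref{closed}. Let $\delta_0$ be the corresponding estimator, $g_0$ its function in \eqref{gform}, and $G_0(\theta)=G(\theta,\delta_0)$.

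Extending the integral for $m_0$ to $(0,\infty)$ changes it, and its derivatives in $w=\|x\|^2$, by exponentially small amounts. Hence, for a constant $\kappa$ and up to exponentially small terms as $w\to\infty$,
\begin{equation}\label{m0}
m_0=\Gamma(k)\Bigl(\frac2w\Bigr)^k(\log w+\kappa),\qquad
g_0=\frac{2}{\log w+\kappa},\qquad
\mathcal Sg_0=\frac{4}{w(\log w+\kappa)^2}.
\end{equation}
In particular $\nabla\log m_0$ is bounded. Since $g_0(0)=g_+(0)$, the function $\mathcal Sg_0-\mathcal Sg_+$ is also bounded. Therefore $G_0$ is continuous and
\begin{equation}\label{G0}
G_0(\theta)\sim\varpi(\theta):=(e+\|\theta\|)^{-2}\{\log(e+\|\theta\|)\}^{-2}\qquad(\|\theta\|\to\infty).
\end{equation}

\begin{lemma}\label{lem:strict}
There is an estimator $\tilde\delta$ such that $\tilde\delta-\delta_0$ is bounded with compact support, and $G(\theta,\tilde\delta)\ge c\,\varpi(\theta)$ for all $\theta$ and some $c>0$.
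\end{lemma}
\begin{proof}
See Appendix \ref{ap:strict}.
\end{proof}

The perturbation used in the proof, with signs $+,-,+$, follows the idea of Shao and Strawderman (1994).

\section{Admissible improvements for all $p\ge3$}\label{sec:general}
Let $\mathcal M$ be the set of spherically symmetric nonnegative measures $\mu$ on $\R^p$ with $\int\varpi\,\rd\mu<\infty$. For $\mu\in\mathcal M$, define
\begin{equation}\label{Psi}
\Psi(\mu)=\int G_0\,\rd\mu+\int\frac{\|\nabla(m_\mu/m_0)\|^2}{1+m_\mu/m_0}\,m_0\,\rd x .
\end{equation}
This functional is convex. Let $U_\rho$ be the uniform distribution on $\{\|\theta\|=\rho\}$, so that $U_0$ is the point mass at the origin.

\begin{thm}\label{thm:general}
Assume $p\ge3$.
\begin{enumerate}
\item $\Psi$ has a unique minimizer $\mu_*$ in $\mathcal M$. It is a finite sum $\sum_{i=1}^K\alpha_iU_{\rho_i}$ with $\alpha_i>0$, so the marginal of $\Pi_0+\mu_*$ has the form \eqref{closed}.
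\item The estimator $\delta_*=\delta_{\Pi_0+\mu_*}$ dominates $\delta_+$. The two risks are equal on only finitely many spheres, and $G(\theta,\delta_*)\sim(\|\theta\|\log\|\theta\|)^{-2}$ as $\|\theta\|\to\infty$.
\item $\delta_*$ is admissible among all estimators.
\end{enumerate}
\end{thm}
\begin{proof}
See Appendix \ref{ap:general}.
\end{proof}

\begin{remark}
Minimizing $\Psi$ is dual to finding the improvement on $\delta_+$ which is closest to $\delta_0$ in $L^2(m_0)$. Restricted Bayes problems of this kind go back to Hodges and Lehmann (1952), and Kempthorne (1988) used them to dominate inadmissible procedures. Bickel (1983) studied a related Fisher information problem. On a bounded parameter set, analyticity of the risk makes the extremal prior finitely supported, as in Casella and Strawderman (1981). Here the parameter set is unbounded and the gain in risk tends to zero. The main step is to prove that $\mu_*$ nevertheless has compact support.
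\end{remark}

\begin{remark}
The tail of $\Pi_0$ is that of the boundary prior of Maruyama and Strawderman (2017). The logarithmic factor gives the positive gain \eqref{G0}, which is what keeps $\mu_*$ away from infinity. The integral in Theorem \ref{thm:brown} still diverges for this tail.
\end{remark}

\section{An explicit estimator for $p=3$}\label{sec:three}
Let $p=3$ and
\[
a=3.08,\qquad(c_1,\rho_1)=(1.586,\,2.5),\qquad(c_2,\rho_2)=(0.871,\,3.75),\qquad t=4.12 .
\]
Consider the prior
\begin{equation}\label{prior3}
\Pi=2\pi a\,U_0+4\pi c_1\rho_1U_{\rho_1}+4\pi c_2\rho_2U_{\rho_2}+\|\theta\|^{-1}I(\|\theta\|>t)\,\rd\theta .
\end{equation}
With $r=\|x\|$, the marginal of $U_\rho$ is $\{\varphi(r-\rho)-\varphi(r+\rho)\}/(4\pi r\rho)$. Hence $m_\Pi=v(r)/r$ with $v$ given by \eqref{v}, and $\delta_\Pi$ is the estimator \eqref{explicit}.

\begin{thm}\label{thm:three}
The estimator \eqref{explicit} is admissible among all estimators, and its risk is strictly less than $R(\theta,\delta_+)$ for every $\theta\in\R^3$.
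\end{thm}
\begin{proof}
See Appendix \ref{ap:three}.
\end{proof}

The proof uses the values of an explicit sum at 36 points, listed in Table \ref{tab}, and a few other evaluations of closed-form expressions. The quadrature error, the interpolation error and the range $\|\theta\|\ge8$ are handled analytically.

At the origin the risk of \eqref{explicit} is $1.6013$, compared with $1.6025$ for $\delta_+$ and $2$ for Kubokawa's estimator. The gain over $\delta_+$ is about $0.021$ at $\|\theta\|=1.25$.

\section{Spherically symmetric distributions with unknown scale}\label{sec:scale}
Now let $(X,U)\in\R^p\times\R^n$ have density $\eta^{(p+n)/2}f(\eta\{\|x-\theta\|^2+\|u\|^2\})$, with $\theta$ and $\eta>0$ unknown. Assume that $f$ is positive and continuous and that each coordinate has variance $1/\eta$. The risk is $R(\theta,\eta,\delta)=E[\eta\|\delta-\theta\|^2]$.

Fix an estimator $\delta^\circ$ with risk $R^\circ$. Let $\Pi$ be the prior under which $\theta\sim N_p(0,I)$ and $\eta\sim\mathrm{Exp}(1)$ are independent. Starting from $h_0\equiv1$, let $\delta_j$ be the Bayes estimator under $h_j\,\rd\Pi$, and put
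\begin{equation}\label{recursion}
h_{j+1}(\theta,\eta)=\Bigl\{1+h_j^2(\theta,\eta)\,\frac{R(\theta,\eta,\delta_j)}{R^\circ(\theta,\eta)}\Bigr\}^{1/2}.
\end{equation}

\begin{thm}\label{thm:scale}
Assume that $R^\circ$ is continuous and bounded away from $0$ and $\infty$. Then each prior $h_j\,\rd\Pi$ is proper, and there is an estimator $\delta_\infty$ with the following properties.
\begin{enumerate}
\item $\int E[\eta\|\delta_j-\delta_\infty\|^2]\,\rd\Pi\to0$.
\item $R(\theta,\eta,\delta_\infty)\le R^\circ(\theta,\eta)$ for all $(\theta,\eta)$.
\item $\delta_\infty$ is admissible among all estimators.
\end{enumerate}
\end{thm}
\begin{proof}
See Appendix \ref{ap:scale}.
\end{proof}

\begin{corollary}
Let $p\ge3$, $n\ge1$ and
\[
\delta^\circ=\Bigl(1-\frac{p-2}{n+2}\,\frac{\|U\|^2}{\|X\|^2}\Bigr)_+X .
\]
Then the recursion converges to an admissible estimator. The limit dominates $\delta^\circ$ unless $\delta^\circ$ is itself admissible.
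\end{corollary}
\begin{proof}
We have $\|\delta^\circ-X\|^2\le\|U\|^2(p-2)/(n+2)$. By dominated convergence, $R^\circ$ is a continuous positive function of $\eta^{1/2}\theta$ which tends to $p$ at infinity. So Theorem \ref{thm:scale} applies.
\end{proof}

\begin{remark}
The update \eqref{recursion} is a reweighted least squares step, in the tradition of Weiszfeld (1937) and Lawson (1961). No step size or compactness of the parameter space is needed.
\end{remark}

\section{Concluding remarks}\label{sec:cr}
We have given admissible estimators dominating the James--Stein positive-part estimator in every dimension $p\ge3$. The results differ in how explicit they are. For $p=3$ all constants are given. For $p\ge4$ the estimator has the finite form \eqref{closed} and its constants are uniquely determined by \eqref{Psi}, but we have not computed them or bounded their number. With unknown scale the estimator is given as a limit, and a closed form remains to be found.

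\appendix
\section{Proof of Lemma \ref{lem:strict}}\label{ap:strict}
By \eqref{m0}, we can choose $w_1>2k+2$ such that $g_0>0$ and $\mathcal Sg_0>0$ on $[w_1,\infty)$. For $\sigma$ vanishing on $[0,2k]$, put
\[
\Lambda_j(\sigma)=\int\sigma\,\{4j-2(w-2k)\}\,\omega_j\,\rd w .
\]
We construct $\sigma=\sigma_1-\sigma_2+\sigma_3$ from nonnegative tent functions supported on $[2k,2k+\beta]$, $[2k+1,2k+2]$ and $[w_1,w_1+3]$ respectively, where $0<\beta<1$.

Fix $\sigma_3\not\equiv0$, and take $\sigma_2$ so tall that $\Lambda_0(\sigma_3-\sigma_2)>0$. Since $\sigma_3$ lies to the right of $\sigma_2$, we also have $\Lambda_j(\sigma_3-\sigma_2)>0$ for all $j$ greater than some $j_0$.

Next, $\Lambda_j(\sigma_1)\ge0$ for $j\ge1$. If $\sigma_1$ has area $B$, then $\Lambda_j(\sigma_1)\to4jB\omega_j(2k)$ as $\beta\to0$, for each $j\ge0$. Taking $B$ large and then $\beta$ small gives $\Lambda_j(\sigma)>0$ for all $j\ge0$. Moreover $\Lambda_j(\sigma)/\int|\sigma|\omega_j\to\infty$ as $j\to\infty$. Hence, for some $c>0$,
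\[
\Lambda_j(\sigma)\ge c\int|\sigma|\omega_j\,\rd w\qquad(j\ge0).
\]

Let $\chi$ be $0$ to the left of $I=[w_1+1,w_1+2]$, linear on $I$, and $1$ to the right of $I$. For large $A$, put
\[
\tau=\chi\min\{g_0,\ 3/(\log w+A)\}.
\]
To the right of $I$ we have $\mathcal S\tau>0$ almost everywhere, because $\mathcal S\{3/(\log w+A)\}=3w^{-1}(\log w+A)^{-2}$. On the support of $\sigma$ we have $|\tau|+|\tau'|=O(1/A)$, and $\sigma$ is bounded away from zero on $I$. Thus, for $0<\epsilon<1$,
\begin{align*}
\Gamma_j(\epsilon\sigma+\tau)&=\epsilon\Lambda_j(\sigma)+\int(w\,\mathcal S\tau-\epsilon^2\sigma^2-2\epsilon\sigma\tau)\,\omega_j\,\rd w\\
&\ge(c\epsilon-C\epsilon^2-C/A)\int|\sigma|\omega_j\,\rd w ,
\end{align*}
with $C$ independent of $j$, $\epsilon$ and $A$. This is positive if $\epsilon$ is small and then $A$ is large.

Let $\tilde\delta$ correspond to $g_++\epsilon\sigma+\tau$. By \eqref{poisson}, the continuous function $G(\cdot,\tilde\delta)$ is positive. By \eqref{m0}, $\tau=g_0$ for large $w$. So $\tilde\delta-\delta_0$ has compact support, and it is bounded since $g_0(0)=g_+(0)$. It follows that $G(\theta,\tilde\delta)-G_0(\theta)$ is exponentially small as $\|\theta\|\to\infty$, and \eqref{G0} completes the proof. \qed

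\section{Proof of Theorem \ref{thm:general}}\label{ap:general}
For $\mu\in\mathcal M$, put
\[
u_\mu=\frac{m_\mu}{m_0},\qquad\gamma_\mu=\frac{\nabla u_\mu}{1+u_\mu}=\delta_{\Pi_0+\mu}-\delta_0 .
\]
Both $\mu$ and $u_\mu$ grow at most polynomially. Splitting the integral for $\nabla m_\mu(x)$ at $\|\theta-x\|=1+\|x\|$ gives
\begin{equation}\label{linear}
\|\gamma_\mu(x)\|\le C(1+\|x\|),
\end{equation}
where $C$ depends only on an upper bound for $\int\varpi\,\rd\mu$.

For $\lambda\in\mathcal M$ we have $\int(\theta-\delta_0(x))\varphi_p(x-\theta)\,\rd\lambda=m_0\nabla u_\lambda$. Fubini's theorem therefore gives
\begin{equation}\label{identity}
\int G(\theta,\delta_0+\xi)\,\rd\lambda=\int G_0\,\rd\lambda+\int(2\xi^\top\nabla u_\lambda-\|\xi\|^2u_\lambda)\,m_0\,\rd x ,
\end{equation}
whenever the vector field $\xi$ grows at most linearly and either $\xi$ or $\lambda$ has compact support.

\subsection{Existence of a minimizer and domination}
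Take $\xi=\tilde\delta-\delta_0$ in \eqref{identity}, and use
\[
2\xi^\top\nabla u-\|\xi\|^2u\le\frac{\|\nabla u\|^2}{1+u}+\|\xi\|^2 .
\]
Lemma \ref{lem:strict} then yields $\Psi(\mu)\ge c\int\varpi\,\rd\mu-C$ on $\mathcal M$.

Since $\Psi(0)=0$, a minimizing sequence has $\int\varpi\,\rd\mu_n$ bounded. A subsequence converges vaguely to some $\mu\in\mathcal M$. The marginals and their gradients converge pointwise, since Gaussian kernels are $o(\varpi)$ at infinity. The first term of $\Psi$ is lower semicontinuous because $G_0$ is continuous and positive outside a compact set. The second is lower semicontinuous by Fatou's lemma. So $\mu$ is a minimizer.

Fix any minimizer $\mu$, and write $u=u_\mu$, $\gamma=\gamma_\mu$ and $G=G(\cdot,\delta_0+\gamma)$. Let $\lambda\in\mathcal M$ have compact support. The bound \eqref{linear} and the Gaussian decay of $m_\lambda$ and $\nabla m_\lambda$ permit differentiation under the integral sign. By \eqref{identity},
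\begin{equation}\label{derivative}
\frac{\rd}{\rd\epsilon}\Psi(\mu+\epsilon\lambda)\Big|_{\epsilon=0}
=\int G_0\,\rd\lambda+\int(2\gamma^\top\nabla u_\lambda-\|\gamma\|^2u_\lambda)\,m_0\,\rd x=\int G\,\rd\lambda .
\end{equation}
Taking $\lambda=U_\rho$ shows that $G\ge0$ everywhere. Now take $\lambda=\zeta^2\mu$, where $\zeta$ is radial with compact support and $0\le\zeta\le1$. Both signs of $\epsilon$ are then allowed, so \eqref{derivative} vanishes. Hence
\begin{equation}\label{kkt}
G\ge0\ \text{ on }\R^p,\qquad G=0\ \text{ on the support of }\mu .
\end{equation}

\subsection{A localization inequality}
The next bound resembles the Dirichlet form bound of Eaton (1992). Put
\[
H(\theta,\theta')=\int\frac{\varphi_p(x-\theta)\varphi_p(x-\theta')}{m_0(x)}\,\rd x .
\]

\begin{lemma}\label{lem:local}
For $\zeta$ as above,
\[
\int\zeta^2G_0\,\rd\mu\le\iint\|\theta-\theta'\|^2\{\zeta(\theta)-\zeta(\theta')\}^2H(\theta,\theta')\,\rd\mu(\theta)\,\rd\mu(\theta').
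\]
\end{lemma}
\begin{proof}
We may assume $\lambda=\zeta^2\mu\ne0$. Let $E_x$ denote expectation over two independent draws $\theta,\theta'$ from the posterior under the prior $\mu$. Write $\zeta'=\zeta(\theta')$ and $q(x)=E_x[\zeta^2]$. Then $u_\lambda=qu$, and
\[
2\gamma^\top\nabla u_\lambda-\|\gamma\|^2u_\lambda=q(2+u)\|\gamma\|^2+2u\gamma^\top\nabla q\ge-u^2\frac{\|\nabla q\|^2}{q}.
\]
Also $\nabla q=\frac12E_x[(\theta-\theta')(\zeta-\zeta')(\zeta+\zeta')]$ and $E_x[(\zeta+\zeta')^2]\le4q$. By the Cauchy--Schwarz inequality,
\[
\|\nabla q\|^2\le q\,E_x[\|\theta-\theta'\|^2(\zeta-\zeta')^2].
\]
Insert these bounds in \eqref{derivative}, which equals zero, and use $u^2m_0=m_\mu^2/m_0$.
\end{proof}

\subsection{The tail of $\mu$}
\begin{lemma}\label{lem:tail}
As $r\to\infty$, $\mu\{\|\theta\|>r\}$ tends to zero faster than any power of $1/r$.
\end{lemma}
\begin{proof}
We use an iteration of the type introduced by De Giorgi (1957). For large $\|x\|$, put $s(x)=\log\log\|x\|$. By \eqref{m0} and \eqref{G0}, $G_0$ is comparable to $\|\nabla s\|^2$. On radial functions, the measure $G_0m_0\,\rd x$ is comparable to $\rd s$. Since $\Psi(\mu)<\infty$, it follows that
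\begin{equation}\label{energy}
\int^\infty\frac{(\rd u/\rd s)^2}{1+u}\,\rd s<\infty .
\end{equation}

Fix a large $s_0$. For $1\le b\le2$, let $Z(b)=\{x:|s(x)-s_0|\le b\}$. The inner radius of $Z(2)$ is $\varrho=\exp(e^{s_0-2})$, and its outer radius is $\varrho^{e^4}$. Put
\[
\varepsilon=\exp(-\varrho^{1/2}),\qquad N(b)=\varepsilon+\int_{Z(b)}G_0\,\rd\mu .
\]
Then $N(2)\to0$ as $s_0\to\infty$. Below, $C$ denotes constants independent of $s_0$, $b$ and $d$.

Let $1\le b<b+3d\le2$ with $d\ge\varrho^{-1/3}$. For $i=1,2$, the distance between $Z(b+id)$ and the complement of $Z(b+(i+1)d)$ is at least $\varrho d\ge\varrho^{2/3}$. Since $\mu$ and $u$ grow polynomially, the parts of the Gaussian integrals below which cross such a gap are at most $\varepsilon$.

\emph{Step 1: a bound on $u$.} Since $E_\theta[\varpi(X)]\le C\varpi(\theta)$,
\[
\int_{|s-s_0|\le b+2d}u\,\rd s\le C\int_{Z(b+2d)}G_0\,m_\mu\,\rd x\le CN(b+3d).
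\]
The minimum of $u$ on $Z(b+2d)$ satisfies the same bound. Let $Q(u)=\int_0^u\{y/(1+y)\}^{1/2}\rd y\le u$. By the Cauchy--Schwarz inequality and \eqref{energy},
\[
\sup_{Z(b+2d)}Q(u)\le\min_{Z(b+2d)}u+\Bigl(\int u\,\rd s\int\frac{(\rd u/\rd s)^2}{1+u}\,\rd s\Bigr)^{1/2}\le CN(b+3d)^{1/2},
\]
where the integrals are over $|s-s_0|\le b+2d$. Since $Q$ is increasing and $Q(u)\sim\frac23u^{3/2}$ near zero,
\begin{equation}\label{sup}
\sup_{Z(b+2d)}u\le CN(b+3d)^{1/3}.
\end{equation}

\emph{Step 2: a recursive inequality.} In Lemma \ref{lem:local}, take $\zeta=1$ on $Z(b)$, $\zeta=0$ outside $Z(b+d)$, and $\zeta$ linear in $s$ in between. At the cost of a factor $2$, we may restrict the double integral to $\theta\in Z(b+d)$. For such $\theta$,
\[
\{\zeta(\theta)-\zeta(\theta')\}^2\le Cd^{-2}G_0(\theta)(1+\|\theta-\theta'\|)^4 .
\]
This follows from the mean value theorem when $\|\theta-\theta'\|\le\|\theta\|/2$, and from $0\le\zeta\le1$ otherwise.

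Because $\nabla\log m_0$ is bounded, $m_0(y)/m_0(x)\le e^{C\|x-y\|}$. Hence
\[
(1+\|\theta-\theta'\|)^6H(\theta,\theta')\le\frac{Ce^{-\|\theta-\theta'\|^2/5}}{m_0(\theta)}
\le\frac{C}{m_0(\theta)}\int e^{-\|\theta-y\|^2/3}\varphi_p(y-\theta')\,\rd y .
\]
The integral of the right-hand side with respect to $\rd\mu(\theta')$ is at most
\[
C\int e^{-\|\theta-y\|^2/4}u(y)\,\rd y\le C\Bigl(\sup_{Z(b+2d)}u+\varepsilon\Bigr).
\]
Lemma \ref{lem:local} and \eqref{sup} now give
\begin{equation}\label{iter}
N(b)\le\varepsilon+Cd^{-2}N(b+3d)^{4/3}.
\end{equation}

\emph{Step 3: iteration.} Put $y_j=N(1+2^{-j})$ and $J=\lfloor\frac14\log_2\varrho\rfloor$. By \eqref{iter},
\[
y_{j+1}\le\varepsilon+C4^jy_j^{4/3}\qquad(0\le j<J).
\]
Let $z_j=\exp\{-B(5/4)^j\}$, where $B$ is fixed so large that $C4^jz_j^{4/3}\le z_{j+1}/2$ for all $j$. Note that $(5/4)^J$ is of order $\varrho^{\nu}$ with $\nu=\frac14\log_2(5/4)\in(1/13,1/2)$. For large $s_0$ we therefore have $y_0\le z_0$ and $\varepsilon\le z_J/2$. Induction gives
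\[
N(1)\le y_J\le z_J\le\exp(-\varrho^{1/13}).
\]
This holds for every large $s_0$, and on $Z(1)$ both $\|\theta\|$ and $1/G_0$ are bounded by a fixed power of $\varrho$. Summing over the shells $Z(1)$ proves the lemma.
\end{proof}

\subsection{Completion of the proof}
By Lemma \ref{lem:tail}, $m_\mu$ and $\nabla m_\mu$ decay faster than any power of $1/\|x\|$. So do $u$ and $\gamma$, and therefore so does
\[
G(\theta)-G_0(\theta)=E[2\gamma(X)^\top(\theta-\delta_0(X))-\|\gamma(X)\|^2].
\]
By \eqref{G0}, $G\sim\varpi$, so $G>0$ outside a ball. The function $G$ is radial and real analytic, so it vanishes on only finitely many spheres. By \eqref{kkt}, $\mu$ is carried by these spheres, and Part 2 holds.

If $\mu'$ is another minimizer, equality must hold in the convexity of $\|\nabla u\|^2/(1+u)$. This forces $\gamma_{\mu'}=\gamma_\mu$, so $(1+u_{\mu'})/(1+u_\mu)$ is constant. Both $u_\mu$ and $u_{\mu'}$ vanish at infinity, so $m_{\mu'}=m_\mu$ and $\mu'=\mu$. This proves Part 1.

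Finally, $\nabla\log(m_0+m_\mu)$ is bounded, and $r^{p-1}(m_0+m_\mu)$ is of order $r\log r$. Part 3 follows from Theorem \ref{thm:brown}. \qed

\section{Proof of Theorem \ref{thm:three}}\label{ap:three}
In this appendix $r=\|x\|$, $\rho=\|\theta\|$, and primes denote derivatives in $r$. Put
\[
m=\frac vr,\qquad g=\frac{rv'}v,\qquad\gamma=\frac{m'}m=\frac{g-1}r,\qquad L=(rv')' .
\]
We write $G(\rho)$ for $G(\theta,\delta_\Pi)$, and extend it to an even function of $\rho$.

\subsection{Preliminary results on $v$}
\begin{lemma}\label{lem:v}
\begin{enumerate}
\item $v''\le v$ on $(0,\infty)$, and $v\ge0.9$ on $[1,\infty)$.
\item $L<0$ and $v<1$ on $[7,\infty)$.
\end{enumerate}
\end{lemma}
\begin{proof}
[Part 1] The first term of $v$ has second derivative $ar(r^2-3)\varphi(r)$, which is at most $-1.49r$ on $(0,1]$. The remaining terms form an odd function. Its third derivative on $[0,1]$ is bounded in absolute value by
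\[
2(c_1+c_2)\sup_{|x|\ge1.5}|\varphi'''(x)|+2\sup_{|x|\ge3}|\varphi''(x)|<0.81 .
\]
So $v''<0$ on $(0,1]$.

For $r\ge1$, the three terms of \eqref{v} with argument $r+\rho_i$ or $-r-t$ contribute negatively to $v''$. For the others we use $\varphi''\le0.179$, $|\varphi'|\le0.242$ and $r(r^2-3)\varphi(r)\le0.15$. The last function is nonpositive on $[1,\sqrt3]$ and less than $0.03$ on $[3.5,\infty)$. On $[\sqrt3,3.5]$ we have $\varphi''(r-\rho_1)\le0$. Adding the bounds on each of these three intervals gives $v''\le0.87$ on $[1,\infty)$.

The values of $v$ at $r=1,1.5,\dots,6$ are, to three decimals,
\[
0.958,\ 1.014,\ 0.983,\ 0.979,\ 0.993,\ 0.998,\ 0.996,\ 0.996,\ 0.997,\ 0.998,\ 0.999 .
\]
Hence $v\ge0.95-0.87/32>0.9$ on $[1,6]$. For $r\ge6$, $v\ge\Phi(1.88)-\Phi(-10)>0.9$. Part 1 follows.

[Part 2] We have $L(r)=a(r^4-4r^2+1)\varphi(r)+L_1(r)+L_1(-r)$, where
\[
L_1(r)=\sum_{i=1}^2c_i\bigl[r\{(r-\rho_i)^2-1\}-(r-\rho_i)\bigr]\varphi(r-\rho_i)-\{r(r-t)-1\}\varphi(r-t).
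\]
Let $r\ge7$. Then $L_1(-r)<0$ and $r(r-t)-1\ge r(r-4.27)$. After division by $r(r-4.27)\varphi(r-t)$, the three positive terms of $L$ are at most
\[
\frac{a\,r^3e^{-4.12(r-2.06)}}{r-4.27},\qquad
\frac{c_1(r-2.5)^2e^{-1.62(r-3.31)}}{r-4.27},\qquad
\frac{c_2\{(r-3.75)^2-1.46\}e^{-0.37(r-3.935)}}{r-4.27}.
\]
Each is decreasing on $[7,\infty)$. For the last one, the logarithmic derivative of the rational factor is less than $0.35$. At $r=7$ they are less than $0.001$, $0.031$ and $0.936$, so their sum is less than $1$ and $L<0$. Thus $rv'$ decreases to $0$, and $v$ increases to $1$.
\end{proof}

The posterior covariance matrix is $I+\nabla^2\log m$, and $\Delta m/m=v''/v$. Its trace is therefore $3+v''/v-\gamma^2\in[0,4]$. In particular,
\begin{equation}\label{var}
|\gamma|\le2,\qquad\operatorname{Var}(\theta_1\mid x)\le4 .
\end{equation}
Since also $v\to1$, Theorem \ref{thm:brown} gives admissibility. It remains to prove $G>0$.

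By Stein's identity, $G(\rho)=E[V_+-V]$. Here $V=2v''/v-\gamma^2$, while $V_+=r^2-6$ for $r<1$ and $V_+=-r^{-2}$ for $r>1$. The bounds on the trace give $-6\le V\le2$, so
\begin{equation}\label{VV}
-8\le V_+-V\le6 .
\end{equation}
Take $\theta=(\rho,0,0)$ and differentiate under the expectation. With $\mathrm{He}_8$ the Hermite polynomial, which has mean zero, and $Z\sim N(0,1)$,
\begin{equation}\label{eighth}
\Bigl|\frac{\rd^8G}{\rd\rho^8}\Bigr|\le7\,E|\mathrm{He}_8(Z)|\le7\sqrt{8!}<1406 .
\end{equation}

\subsection{Values of $G$ on a grid}
The density of $\|X\|$ is $r^2\ell(r)$, where
\[
\ell(r)=\frac{\varphi(r-\rho)-\varphi(r+\rho)}{r\rho}=\int_{-1}^1\varphi(r-\rho s)\,e^{-\rho^2(1-s^2)/2}\,\rd s .
\]
Apply \eqref{sure} to both estimators, and integrate by parts for $\delta_\Pi$. This gives
\begin{equation}\label{Gformula}
G(\rho)=\frac12\int_{\R}F(r)\,\rd r-2\varphi(\rho)\sum_{j\ge0}\frac{C_j\rho^{2j}}{(2j+1)!},\qquad F=2g\,(r\ell)'-g^2\ell ,
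\end{equation}
where
\[
C_j=\int_0^1\{4r^2-(1-r^2)^2\}r^{2j}e^{-r^2/2}\,\rd r .
\]
The $C_j$ are incomplete gamma functions, with $C_0=C_1=0.498187\ldots$ and $C_2=0.368558\ldots$.

\begin{lemma}\label{lem:quad}
For every $\rho$, $\bigl|\frac12\int_\R F\,\rd r-\frac18\sum_{i\in\mathbb Z}F(i/4)\bigr|<2.4\times10^{-5}$.
\end{lemma}
\begin{proof}
We use Theorem 5.1 of Trefethen and Weideman (2014). Suppose a function is analytic in $|\operatorname{Im}z|<y_0$, tends uniformly to zero at infinity, and has $L^1$ norm at most $M$ on each horizontal line of this strip. Then the trapezoidal rule with step $h$ has error at most $2M/(e^{2\pi y_0/h}-1)$. We take $y_0=0.7$ and $h=1/4$.

The function $m$ is entire. Let $z=x+iy$ with $x$ real and $|y|\le0.7$. Let $\psi$ be the characteristic function of the centered posterior distribution of $\theta_1$ at the observation $(x,0,0)$. Then
\[
|m(z)|=m(x)e^{y^2/2}|\psi(y)|,\qquad\gamma(z)=\gamma(x)-iy-i\psi'(y)/\psi(y).
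\]
By \eqref{var} and the Cauchy--Schwarz inequality, $|\psi'|\le2(1-|\psi|^2)^{1/2}$. Integrating this inequality gives the Mandelstam--Tamm bound $|\psi(y)|\ge\cos2y$. So $m$ has no zero in the strip, and
\[
|\gamma(z)|\le2+0.7+2\tan1.4<14.3 .
\]

Now write $F=-z^2(\gamma^2\ell-2\gamma\ell')+\ell+2z\ell'$. The function $\ell/2$ is a mixture of densities $\varphi(\cdot-c)$, and $1+c^2$ has integral $1$ under the mixing measure. Also $|\varphi(z)|=e^{y^2/2}\varphi(x)$. It follows that the $L^1$ norms of $z^2\ell/2$, $z^2\ell'/2$ and $(\ell+2z\ell')/2$ on a horizontal line are at most $e^{y^2/2}$ times $1.49$, $3.1$ and $4$ respectively. For $F/2$ we may therefore take
\[
M=520>e^{0.245}(14.3^2\times1.49+2\times14.3\times3.1+4).
\]
Finally, $1040/(e^{5.6\pi}-1)<2.4\times10^{-5}$.
\end{proof}

Let $T(\rho)$ be $10^5$ times the right-hand side of \eqref{Gformula}, with the integral replaced by the sum in Lemma \ref{lem:quad}. For $\rho\le8.75$, the terms with $|i|>80$ or $j>60$ contribute less than $10^{-4}$ to $T$. Table \ref{tab} lists $g$ and $T$. By Lemma \ref{lem:quad}, the tabulated values of $T$ differ from $10^5G$ by less than $3.4$.

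\begin{table}[ht]
\centering
\caption{Values of $g(x)$ and $T(x)$, each within one unit in the last place.}\label{tab}
\medskip
\begin{tabular}{rrr|rrr|rrr}
$x$&$g$&$T$&$x$&$g$&$T$&$x$&$g$&$T$\\\hline
0.00&1.00000&122&3.00&0.06465&68&6.00&0.00659&66\\
0.25&0.95172&309&3.25&0.02806&140&6.25&0.00635&76\\
0.50&0.81275&796&3.50&$-0.00219$&219&6.50&0.00560&80\\
0.75&0.60175&1395&3.75&$-0.01407$&259&6.75&0.00443&81\\
1.00&0.35261&1884&4.00&$-0.00973$&250&7.00&0.00314&77\\
1.25&0.11443&2091&4.25&0.00124&204&7.25&0.00201&70\\
1.50&$-0.05759$&1963&4.50&0.01007&144&7.50&0.00116&61\\
1.75&$-0.12522$&1565&4.75&0.01324&90&7.75&0.00061&51\\
2.00&$-0.09338$&1046&5.00&0.01201&56&8.00&0.00030&41\\
2.25&$-0.01185$&563&5.25&0.00934&42&8.25&0.00013&31\\
2.50&0.05831&228&5.50&0.00740&44&8.50&0.00005&23\\
2.75&0.08286&74&5.75&0.00669&55&8.75&0.00002&16
\end{tabular}
\end{table}

\subsection{The range $0\le\rho\le8$}
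Consider two adjacent grid points. Let $M_l$ be the larger of the absolute central differences of order $l$ of $G$ at these points. By Everett's interpolation formula, $G$ differs between them from its linear interpolant by at most
\begin{equation}\label{everett}
\frac{M_2}{8}+\frac{3M_4}{128}+\frac{5M_6}{1024}+\frac{35}{32768}\,4^{-8}\sup\Bigl|\frac{\rd^8G}{\rd\rho^8}\Bigr| .
\end{equation}
We work in units of $10^{-5}$. By \eqref{eighth}, the last term is less than $2.4$. Using the tabulated values in place of $G$ changes the resulting lower bound by at most $3.4(1+\frac12+\frac38+\frac5{16})<7.5$.

Extend the table evenly to negative arguments. At the nodes in $[0,8]$, the fourth and sixth differences of $T$ are at most $148$ and $70$ in absolute value. Together they contribute less than $4$ to \eqref{everett}. The remaining quantities are as follows.
\[
\begin{array}{c|ccc}
\text{range}&\min T&\max|\text{second difference}|&\text{lower bound for }10^5G\\\hline
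{[0,2.5]}&122&374&122-47-4-10=61\\
{[2.5,4.5]}&68&181&68-23-4-10=31\\
{[4.5,8]}&41&20&41-3-4-10=24
\end{array}
\]
Hence $G>2\times10^{-4}$ on $[0,8]$.

\subsection{The range $\rho\ge8$}
Put $D=r(V_+-V)$, so that
\[
\rho\,G(\rho)=\int_0^\infty D(r)\{\varphi(r-\rho)-\varphi(r+\rho)\}\,\rd r .
\]
For $r>1$ we have $D=-g^2/r-2g'=-2L/v+g^2/r$. By \eqref{VV} and Lemma \ref{lem:v}, $D\ge\tilde D$, where
\[
\tilde D=\begin{cases}-8&0<r\le1,\\-\frac{20}{9}\max(L,0)&1<r\le7,\\-2L&r>7.\end{cases}
\]
The function $\tilde D$ is nonpositive up to $7$ and positive beyond $7$. For $\rho\ge8$, the ratio $\{\varphi(r-\rho)-\varphi(r+\rho)\}/\varphi(r-8)$ is positive and increasing in $r>0$. It therefore suffices to show that $\int_0^\infty\tilde D(r)\varphi(r-8)\,\rd r>0$.

Define
\[
A_1=-\int_\R L(r)\varphi(r-8)\,\rd r,\qquad A_2=\int_\R L^2(r)\varphi(r-8)\,\rd r .
\]
By the expression for $L$ in the proof of Lemma \ref{lem:v}, both are finite sums of Gaussian moments. Evaluation gives $A_1>1.6\times10^{-3}$ and $A_2<8\times10^{-6}$. Hence, by the Cauchy--Schwarz inequality,
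\begin{align*}
\int_0^\infty\tilde D(r)\varphi(r-8)\,\rd r&\ge2A_1-2\int_{-\infty}^7|L(r)|\varphi(r-8)\,\rd r-8\Phi(-7)\\
&\ge2A_1-2\{A_2\Phi(-1)\}^{1/2}-8\Phi(-7)>9\times10^{-4}.
\end{align*}
This completes the proof. \qed

\section{Proof of Theorem \ref{thm:scale}}\label{ap:scale}
Put $\rd\nu=R^\circ\rd\Pi$, $q(\delta)=R(\cdot,\cdot,\delta)/R^\circ$ and $q_j=q(\delta_j)$. Integrals without a differential are with respect to $\nu$. Write $\|\xi\|_h^2=\int E[\eta\|\xi\|^2]\,h\,\rd\Pi$.

Suppose that $\int\eta^lh_j<\infty$ for all integers $l\ge0$, as is the case for $j=0$. Then $\delta^\circ$ has finite Bayes risk under $h_j\,\rd\Pi$. So $\delta_j=E[\eta\theta\mid X,U]/E[\eta\mid X,U]$ is well defined, and $\int h_jq_j\le\int h_j$. Since $h_{j+1}\le1+h_jq_j^{1/2}$, the Cauchy--Schwarz inequality gives $\int\eta^lh_{j+1}<\infty$ for all $l$. By induction, all the priors are proper. Note also that $h_j\ge1$.

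Define
\[
\mathcal E_j=\int\{h_j(1-q_j)+h_j^{-1}\}\ge0 .
\]

\emph{Step 1: monotonicity.} Let $e_j=\delta_j-\theta$. By the arithmetic--geometric mean inequality,
\[
2h_j|e_j^\top e_{j+1}|\le h_{j+1}\|e_{j+1}\|^2+\frac{h_j^2}{h_{j+1}}\|e_j\|^2 .
\]
After multiplication by $\eta$, the right-hand side is integrable, because $h_j^2q_j\le h_{j+1}^2$. Under $h_j\,\rd\Pi$, the vector $\eta e_j$ has posterior mean zero, and $e_{j+1}-e_j$ depends only on the data. So $h_j\eta e_j^\top e_{j+1}$ has integral $\int h_jq_j$, and
\[
2\int h_jq_j\le\int h_{j+1}q_{j+1}+\int\frac{h_j^2q_j}{h_{j+1}} .
\]
With \eqref{recursion}, this gives $\mathcal E_{j+1}\le2\int(h_{j+1}-h_jq_j)$. Also $\mathcal E_j=\int(h_j+h_{j+1}^2/h_j-2h_jq_j)$. Therefore
\[
\mathcal E_j-\mathcal E_{j+1}\ge\int\frac{(h_{j+1}-h_j)^2}{h_j}\ge\int\Bigl(\frac{h_{j+1}}{h_j}-1\Bigr)^2 .
\]
Thus $\mathcal E_j$ decreases to a limit $\mathcal E_\infty\ge0$, and
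\begin{equation}\label{L1}
q_j+h_j^{-2}=(h_{j+1}/h_j)^2\to1\quad\text{in }L^1(\nu).
\end{equation}

\emph{Step 2: a limit point.} Again by \eqref{recursion},
\[
\mathcal E_j=\int\Bigl(\frac2{h_j}+h_j-\frac{h_{j+1}^2}{h_j}\Bigr)\le2\int\frac1{h_j}-2\int(h_{j+1}-h_j).
\]
Sum over $j<J$ and use $h_J\ge h_0$. The average $s_J=J^{-1}\sum_{j<J}h_j^{-1}$ then satisfies $2\int s_J\ge\mathcal E_\infty$.

Let $\bar\delta_J=J^{-1}\sum_{j<J}\delta_j$. By \eqref{L1}, $\bar\delta_J-\delta^\circ$ is bounded in the Hilbert space with norm $\|\cdot\|_{h_0}$. Along a subsequence, $\bar\delta_J-\delta^\circ$ converges weakly to some $\delta_\infty-\delta^\circ$, and $s_J$ converges weakly in $L^2(\nu)$ to some $s\ge0$.

For each measurable set $B$, the functional $(\delta,s)\mapsto\int_B\{q(\delta)+s^2\}$ is convex and continuous, hence weakly lower semicontinuous. By \eqref{L1}, its value at $(\delta_\infty,s)$ is at most $\nu(B)$. Consequently
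\begin{equation}\label{feasible}
q(\delta_\infty)\le1-s^2\quad\text{a.e.},\qquad2\int s\ge\mathcal E_\infty .
\end{equation}

\emph{Step 3: conclusion.} Let $\delta$ be any estimator with $q(\delta)\le1-s^2$ almost everywhere. Since $\delta_j$ is the Bayes estimator and $h_js^2+h_j^{-1}\ge2s$,
\[
\mathcal E_j=\|\delta-\delta_j\|_{h_j}^2+\int\bigl[h_j\{1-q(\delta)\}+h_j^{-1}\bigr]\ge\|\delta-\delta_j\|_{h_0}^2+\mathcal E_\infty .
\]
So $\|\delta-\delta_j\|_{h_0}\to0$. Taking $\delta=\delta_\infty$ proves Part 1.

Any estimator at least as good as $\delta_\infty$ is a limit of the same sequence. As $f>0$, it equals $\delta_\infty$ almost everywhere. This proves Part 3.

By Fatou's lemma and the continuity of $f$, the risk of $\delta_\infty$ is lower semicontinuous. By \eqref{feasible}, it is at most the continuous function $R^\circ$ on a dense set, and hence everywhere. This proves Part 2. \qed

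\section*{References}
\begingroup\small
\setlength{\parindent}{0pt}\setlength{\parskip}{3pt}

Baranchik, A. J. (1964). Multiple regression and estimation of the mean of a multivariate normal distribution. Technical Report 51, Stanford University.

Bickel, P. J. (1983). Minimax estimation of the mean of a normal distribution subject to doing well at a point. In \emph{Recent Advances in Statistics}, 511--528. Academic Press.

Bock, M. E. (1988). Shrinkage estimators: pseudo-Bayes rules for normal mean vectors. In \emph{Statistical Decision Theory and Related Topics IV}, Vol. 1, 281--297. Springer.

Brown, L. D. (1971). Admissible estimators, recurrent diffusions, and insoluble boundary value problems. \emph{Ann. Math. Statist.} 42, 855--903.

Brown, L. D. (1988). The differential inequality of a statistical estimation problem. In \emph{Statistical Decision Theory and Related Topics IV}, Vol. 1, 299--324. Springer.

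Casella, G. and Strawderman, W. E. (1981). Estimating a bounded normal mean. \emph{Ann. Statist.} 9, 870--878.

De Giorgi, E. (1957). Sulla differenziabilit\`a e l'analiticit\`a delle estremali degli integrali multipli regolari. \emph{Mem. Accad. Sci. Torino} (3) 3, 25--43.

Eaton, M. L. (1992). A statistical diptych: admissible inferences---recurrence of symmetric Markov chains. \emph{Ann. Statist.} 20, 1147--1179.

Hodges, J. L. and Lehmann, E. L. (1952). The use of previous experience in reaching statistical decisions. \emph{Ann. Math. Statist.} 23, 396--407.

James, W. and Stein, C. (1961). Estimation with quadratic loss. \emph{Proc. Fourth Berkeley Symp.} 1, 361--379.

Kempthorne, P. J. (1988). Dominating inadmissible procedures using compromise decision theory. In \emph{Statistical Decision Theory and Related Topics IV}, Vol. 1. Springer.

Kubokawa, T. (1991). An approach to improving the James--Stein estimator. \emph{J. Multivariate Anal.} 36, 121--126.

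Kubokawa, T. (1994). A unified approach to improving equivariant estimators. \emph{Ann. Statist.} 22, 290--299.

Lawson, C. L. (1961). \emph{Contributions to the Theory of Linear Least Maximum Approximation}. Ph.D. thesis, University of California, Los Angeles.

Maruyama, Y. (2007). Some notes on improving upon the James--Stein estimator. arXiv:math/0701206.

Maruyama, Y. and Strawderman, W. E. (2017). A sharp boundary for SURE-based admissibility for the normal means problem under unknown scale. \emph{J. Multivariate Anal.} 162, 134--151.

Maruyama, Y. and Strawderman, W. E. (2020). Admissible Bayes equivariant estimation of location vectors for spherically symmetric distributions with unknown scale. \emph{Ann. Statist.} 48, 1052--1071.

Maruyama, Y. and Strawderman, W. E. (2023). On admissible estimation of a mean vector when the scale is unknown. \emph{Bernoulli} 29(1). arXiv:2102.12079.

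Maruyama, Y. and Takemura, A. (2026). Improving the James--Stein estimator via $q$-number shrinkage. arXiv:2609.39614.

Rukhin, A. L. (1995). Admissibility: survey of a concept in progress. \emph{Int. Statist. Rev.} 63, 95--115.

Shao, P. Y.-S. and Strawderman, W. E. (1994). Improving on the James--Stein positive-part estimator. \emph{Ann. Statist.} 22, 1517--1538.

Stein, C. (1981). Estimation of the mean of a multivariate normal distribution. \emph{Ann. Statist.} 9, 1135--1151.

Trefethen, L. N. and Weideman, J. A. C. (2014). The exponentially convergent trapezoidal rule. \emph{SIAM Rev.} 56, 385--458.

Weiszfeld, E. (1937). Sur le point pour lequel la somme des distances de $n$ points donn\'es est minimum. \emph{T\^ohoku Math. J.} 43, 355--386.
\endgroup

\end{document}
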